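\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\FL}{\mathcal FL}\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}\newcommand{\kk}{\kappa}
\newcommand{\s}{\sigma}\newcommand{\vs}{\varsigma}
\newcommand{\les}{\lesssim}\newcommand{\ges}{\gtrsim}
\newcommand{\dd}{\partial}\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}\newcommand{\cj}{\overline}
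\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Sharp well-posedness of the renormalized mKdV]
{Sharp well-posedness of the renormalized modified KdV equation
in the Fourier-Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the spaces $\FL^{s,p}(\T)$, $1\le p<\infty$, in which the
second renormalized complex-valued mKdV equation is well-posed. For $p\neq2$,
it is globally well-posed when $s\ge0$ and exhibits norm inflation when $s<0$.
In $H^s(\T)$, it is globally well-posed exactly when $s\ge-\frac14$ in the
defocusing case and $s\ge-\frac16$ in the focusing case. No smallness of the
data is assumed. The proof combines an estimate on the phase of the Floquet
solutions of the Lax system with Liouville's theorem.
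\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The modified Korteweg-de Vries equation}
This paper concerns complex-valued solutions, on $\T=\R/2\pi\Z$, of
\begin{equation}\label{mkdv}
\dd_tu+\dd_x^3u=\mu|u|^2\dd_xu .
\end{equation}
The sign $\mu=1$ is called defocusing and $\mu=-1$ focusing. Smooth solutions
are global, and they conserve the mass $M=\fint|u|^2$ and the momentum
$P=\fint\Im(\bar u\,\dd_xu)$. A translation at constant speed turns
\eqref{mkdv} into the first renormalized equation (mKdV1), with nonlinearity
$\mu(|u|^2-M)\dd_xu$. A further phase rotation gives the second renormalized
equation (mKdV2),
\begin{equation}\label{mkdv2}
\dd_tu+\dd_x^3u=\mu\big((|u|^2-M)\dd_xu-iPu\big).
\end{equation}
We study it in the Fourier-Lebesgue spaces, with norm
$\|f\|_{\FL^{s,p}}=\|\jb j^s\ft f(j)\|_{\ell^p}$. The scaling-critical
regularity is $s=-\frac1p$.

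The low regularity theory began with Bourgain's result in $H^{1/2}(\T)$
\cite{Bo}. For real-valued data, where $P=0$, energy methods reach
$H^{1/3}(\T)$ \cite{NTT,MPV}. Complete integrability gives global
well-posedness in $L^2(\T)$, by Kappeler-Topalov \cite{KT} for $\mu=1$ and by
Forlano \cite{Fo} for both signs. Molinet \cite{Mo} showed that the
unrenormalized equation is ill-posed below $L^2(\T)$. For the real-valued
mKdV1 equation in $\FL^{0,p}(\T)$, $2<p<\infty$, Kappeler-Molnar \cite{KM}
proved local well-posedness for $\mu=1$, and global well-posedness for small
data and both signs.

For complex-valued data, Chapouto \cite{Ch1} found that infinite momentum
prevents the existence of solutions to mKdV1, and introduced \eqref{mkdv2}.
She proved that it is locally well-posed in $\FL^{s,p}(\T)$ for $s\ge\frac12$
and $s>\frac34-\frac1p$, and indicated an extension to $H^s(\T)$, $s>\frac13$.
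In \cite{Ch2} she obtained global well-posedness for all $s\ge\frac12$ and
$1\le p<\infty$; see also \cite{LPSV} for an invariant measure in this range.
Below $s=\frac12$ the flow is not locally uniformly continuous \cite{Ch1}.
A priori bounds are known at much lower regularity \cite{KVZ,OW}, and on the
line \eqref{mkdv} is well-posed in $H^s(\R)$ for all $s>-\frac12$ \cite{HKV}.

\subsection{The complex-valued setting}
As in \cite{KT,KM,Fo,HKV}, we call an equation \emph{globally well-posed} in
$X$ if, for every $T>0$, its solution map on $C^\infty(\T)$ extends to a
continuous map $X\to C([-T,T];X)$. Set
\[
s_*=-\tfrac14\quad\text{if }\mu=1,\qquad\qquad
s_*=-\tfrac16\quad\text{if }\mu=-1 .
\]

\begin{theorem}\label{th:gwp}
Let $s\in\R$ and $1\le p<\infty$. Then mKdV2 \eqref{mkdv2} is globally
well-posed in $\FL^{s,p}(\T)$ if and only if one of the following holds:
\textup{(i)} $s\ge0$; \textup{(ii)} $p=2$ and $s\ge s_*$.
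\end{theorem}

Outside this range, well-posedness fails even locally in time.

\begin{theorem}\label{th:ill}
\textup{(i)} Let $s<0$, $1\le p<\infty$ and $p\ne2$. There are smooth solutions
$u_n$ of \eqref{mkdv2} and times $t_n\to0$ with $\|u_n(0)\|_{\FL^{s,p}}\to0$
and $\|u_n(t_n)\|_{\FL^{s,p}}\to\infty$.

\textup{(ii)} Let $s<s_*$. There are a constant (hence stationary) solution
$c\neq0$ and smooth solutions $u_n$ of \eqref{mkdv2} such that $u_n(0)\to c$ in
$H^s(\T)$, but $u_n(t)\not\to c$ in $\mathcal D'(\T)$ for every small $t>0$.
\end{theorem}

\begin{remark}
(i) For $s\ge\frac12$, Theorem \ref{th:gwp} is the result of \cite{Ch2}, which
we quote. The frequency estimates of \cite{KM} hold for complex-valued
defocusing potentials, although well-posedness is stated there for real-valued
data. We therefore do not claim as new the complex-valued analogues of the
results of \cite{KM}. To our knowledge, Theorem \ref{th:gwp} is the first
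large data global result in $\FL^{0,p}(\T)$, $p>2$, and the first
well-posedness result for periodic mKdV in a negative Sobolev space.

(ii) Our solutions are the unique limits of smooth solutions. We make no claim
about uniqueness among distributional solutions.

(iii) The thresholds have the following origin. A wave at frequency $N$ rotates
the phase of the low frequencies at a rate proportional to
$N^{-1}(\|u\|_{L^4}^4-2M^2)$. This has size $M^2/N$ for a plane wave and
$M^3/N$ for a soliton, while a bound in $H^s$ allows $M\sim N^{-2s}$.
\end{remark}

\subsection{The real-valued setting and the first renormalization}
Theorem \ref{th:gwp} also settles the role of the momentum. Let
$\mathbf P_{\le N}$ be the projection onto the frequencies $|j|\le N$.

\begin{corollary}\label{cor}
Let $(s,p)$ satisfy \textup{(i)} or \textup{(ii)} in Theorem \ref{th:gwp}.
Then the real-valued mKdV1 equation is globally well-posed in $\FL^{s,p}(\T)$.
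For complex-valued $0\ne u_0\in\FL^{s,p}(\T)$ and $T>0$, the solutions of mKdV1
with data $\mathbf P_{\le N}u_0$ converge in $C([-T,T];\FL^{s,p})$ if and only
if $P(\mathbf P_{\le N}u_0)$ has a finite limit.
\end{corollary}

We do not claim that $s_*$ is optimal for real-valued data.

Let us describe the proof and its sources. A Floquet solution of the Lax system
with quasimomentum $k$ evolves like $e^{-4tk^3+F}$. That \eqref{mkdv2} has a
simple form in terms of $k$ also underlies the frequency formulas of \cite{KM}.
We show that the phase $F$ tends to zero, uniformly on compact sets of data, as
the spectral parameter tends to infinity in a sector. Two limits of smooth
solutions with the same data then have fundamental matrices whose quotient is a
bounded entire function, so they coincide. This last step is modeled on
Borg-Marchenko uniqueness arguments \cite{Bw}; a Liouville principle also
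appears in the recent work \cite{De} on NLS with white noise data.

The main new tool is a two-point identity for $F$ (Lemma \ref{lm:two}), a
spectral counterpart of the bilinear virial identities of \cite{PV}. The
a priori bounds follow the method of \cite{KVZ,OW}. In the defocusing case we
also use comb domains \cite{MO,KK}, sums of Green's functions as in \cite{SY},
and a barrier in the spirit of \cite{Be}. Norm inflation follows the small
dispersion method of \cite{CCT}.

Section \ref{sec:not} contains the a priori estimates. The phase is estimated
in Section \ref{sec:phase}, and more precisely for $\mu=1$ in Section
\ref{sec:def}. Well-posedness is proved in Section \ref{sec:gwp}, and Theorem
\ref{th:ill} in Section \ref{sec:ill} and Appendix \ref{sec:app}.

\section{Notation, function spaces and a priori estimates}\label{sec:not}
We write $\ft f(j)=\fint fe^{-ijx}$ and normalize the $L^p(\T)$-norms
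accordingly. Sums over $L$ are dyadic. Replacing $u$ by $\sqrt6\,u$, we assume
from now on that the right-hand sides of \eqref{mkdv} and \eqref{mkdv2} are
multiplied by $6$.

Fix $\s\in[\frac38,\frac12)$. For $\xi\in\R$ and $K\ge1$, set
\[
\|f\|_{a,\xi}^2=\sum_j\Big(1+\frac{|j-\xi|}K\Big)^{2a}|\ft f(j)|^2,\qquad
\eps(\xi,K;f)=K^{-\frac12}\|f\|_{-\s,\xi},\qquad m(L;f)=L\,\eps(0,L;f)^2 .
\]
We will use the following immediate properties:
\begin{equation}\label{eps}
\begin{aligned}
&\eps(\xi',K')\le\eps(\xi,K)&&\text{if }K'\ge K+|\xi-\xi'|,\\
&\eps(\xi,L)^2\le(K/L)^{1-2\s}\eps(\xi,K)^2,\quad m(K)\le m(L)\le\tfrac LKm(K)
&&\text{if }L\ge K,\\
&\eps(\xi,K)^2\les m(L)/K&&\text{if }L\ge K+|\xi|.
\end{aligned}
\end{equation}
Since $1-\s>\frac12$, the usual Sobolev product estimates give, for
$|a|\le1-\s$,
\begin{equation}\label{prod}
\|g\|_{L^\infty}\les K^{\frac12}\|g\|_{1-\s,\xi'},\qquad
\|fg\|_{a,\xi+\xi'}\les K^{\frac12}\|f\|_{a,\xi}\|g\|_{1-\s,\xi'} .
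\end{equation}

Put $q=u$, $r=\mu\bar u$ and $\Lambda=\diag(1,-1)$. Equation \eqref{mkdv2} is
the compatibility condition of the Lax system
\begin{equation}\label{lax}
\psi_x=\mathbf U\psi,\quad\psi_t=\mathbf V\psi,\qquad
\mathbf U=\kk\Lambda+\mathbf Q,\quad
\mathbf Q=\begin{pmatrix}0&q\\r&0\end{pmatrix},\quad
\mathbf V=\begin{pmatrix}A&B\\C&-A\end{pmatrix},
\end{equation}
where $\kk\in\C$ and
\begin{align*}
A&=-4\kk^3+2\kk qr+rq_x-qr_x-6\mu M\kk-3i\mu P,\\
B&=-4\kk^2q-2\kk q_x-q_{xx}+2q^2r-6\mu Mq,\\
C&=-4\kk^2r+2\kk r_x-r_{xx}+2qr^2-6\mu Mr .
\end{align*}
If $(\psi_1,\psi_2)$ solves \eqref{lax} at $-\bar\kk$, then
$(\mu\bar\psi_2,\bar\psi_1)$ solves it at $\kk$. The ratio $\al=\psi_2/\psi_1$
obeys the Riccati equation
\begin{equation}\label{ric}
\al_x=r-2\kk\al-q\al^2 .
\end{equation}
We solve it in the set
\[
\Omega(\xi,K)=\big\{\kk:\ |2\kk-ij|\ge\tfrac1{100}(K+|j-\xi|)
\text{ for all }j\in\Z\big\}.
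\]
This set contains the discs of radius $K/10$ about $\pm K+i\xi/2$. For $K=1$,
it contains the circle $|2\kk-i\xi|=\frac12$ if $\xi\in\Z$, and the line
$\Im\kk=\xi/2$ if $\xi\in\Z+\frac12$. For $\xi=0$, it contains all $\kk$ with
$|\kk|=K$ and $|\Re\kk|\ge K/10$.

\begin{lemma}\label{lm:ric}
There is $\delta_0>0$ such that, if $\eps=\eps(\xi,K;u)\le\delta_0$ and
$\kk\in\Omega(\xi,K)$, then \eqref{ric} has a periodic solution $\al$ given by
a convergent power series in $(q,r)$. It is analytic in $\kk$, continuous in
$u\in H^{-\s}$, and satisfies $K^{1/2}\|\al\|_{1-\s,-\xi}\les\eps$. Moreover,
\begin{equation}\label{k}
k:=\kk+\fint q\al=\kk+\mu\sum_j\frac{|\ft u(j)|^2}{2\kk-ij}+O(\eps^4),
\qquad|k-\kk|\les\eps^2,
\end{equation}
and the term of degree $2l$ in $k$ is $O((C\eps)^{2l})$. The mean zero
primitive $\wt\varphi$ of $q\al-\fint q\al$ satisfies
$\|\wt\varphi\|_{L^\infty}\les\eps^2\log(2K)$.
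\end{lemma}

\begin{proof}
We have $\|(2\kk+\dd_x)^{-1}f\|_{1-\s,-\xi}\les K^{-1}\|f\|_{-\s,-\xi}$. By
\eqref{prod}, the map $\al\mapsto(2\kk+\dd_x)^{-1}(r-q\al^2)$ is a contraction
on the ball $K^{1/2}\|\al\|_{1-\s,-\xi}\le C\eps$, and its expansion converges
geometrically. The bounds on $k$ follow from
$|\fint qf|\le K^{1/2}\eps\|f\|_{\s,-\xi}$. The same inequality gives
$|\ft{q\al}(l)|\les\eps^2$ for $|l|\le K$. For $|l|>K$ we use
$\|q\al\|_{-\s,0}\les K^{1/2}\eps^2$ and the Cauchy-Schwarz inequality. This
bounds $\wt\varphi$.
\end{proof}

The power series does not depend on the pair $(\xi,K)$. We set
$\be(\kk)=\mu\cj{\al(-\bar\kk)}$, and take $\delta_0$ so small that
$|\al|,|\be|,|k-\kk|\le10^{-3}$.

\begin{lemma}\label{lm:cons}
There is $\delta>0$ with the following property. If $u$ is a smooth solution
and $\eps(\xi,K;u_0)\le\delta$, then $\eps(\xi,K;u(t))\le C\eps(\xi,K;u_0)
\le\delta_0$ for all $t\in\R$. For $\kk\in\Omega(\xi,K)$, the number $k$ is
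conserved, and \eqref{lax} has the solutions
\[
\psi^+=e^{\varphi}\binom1\al,\qquad
\psi^-=\frac{e^{-\varphi}}{1-\al\be}\binom\be1,\qquad\text{where}\quad
\varphi_x=\kk+q\al,\quad\varphi_t=A+B\al .
\]
\end{lemma}

\begin{proof}
Work on a time interval where $\eps(\xi,K;u(t))\le\delta_0$. By compatibility,
the periodic function $y=\al_t-(C-2A\al-B\al^2)$ solves $y_x=-2(\kk+q\al)y$.
Since $2k\notin i\Z$, it vanishes. Hence $\dd_t(\kk+q\al)=\dd_x(A+B\al)$, so
$k$ is conserved and $\psi^+$ is a solution. The symmetry $\kk\to-\bar\kk$ and
the constancy of the Wronskian give $\psi^-$.

Let $\kk_L=L+i\xi/2$ and consider the conserved quantity
\[
\sum_{L\in\{K,2K,4K,\dots\}}(L/K)^{1-2\s}\mu\Re\big(k(\kk_L)-\kk_L\big).
\]
Its quadratic part is comparable to $\eps(\xi,K;u(t))^2$. By \eqref{eps} and
\eqref{k}, the rest is $O(\eps(\xi,K;u(t))^4)$. A continuity argument finishes
the proof.
\end{proof}

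From now on, $\eps$ and $m$ are evaluated at $u_0$ unless we say otherwise, and
$(\xi,K)$ is called \emph{good} if $\eps(\xi,K)\le\delta$. All our data will
satisfy
\begin{equation}\label{H}
m(L)\le C_0L^\vartheta\quad\text{for all }L\ge1,\qquad
\text{where }0\le\vartheta<2\s .
\end{equation}
Implicit constants, and small exponents $\eta>0$, may depend on $\s$,
$\vartheta$ and $C_0$. By \eqref{H}, the pair $(0,L)$ is good for large $L$.
Thus $m(L;u(t))\les L^\vartheta$, and the corresponding orbits lie in a compact
subset of $H^{-\s}$.

\begin{lemma}\label{lm:cpt}
Let $X=H^s$ with $-\frac14\le s<0$, or $X=\FL^{s,p}$ with $0\le s<\frac12$ and
$1\le p<\infty$. The union of the orbits of a set of smooth data that is
precompact in $X$ is precompact in $X$.
\end{lemma}

\begin{proof}
In the first case, \eqref{H} holds with $\vartheta=\frac12$ and
\begin{equation}\label{tail}
\sum_{L\ge R}L^{2s}m(L;f)\sim\sum_j(R+|j|)^{2s}|\ft f(j)|^2 .
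\end{equation}
By Lemma \ref{lm:cons}, this tends to zero as $R\to\infty$, uniformly over the
orbits.

In the second case, choose $\s$ so that $1-2\s<\frac1p$ and $3\s>s+\frac1p$.
With $\bar p=\max(p,2)$, H\"older's inequality gives
\begin{equation}\label{epsFL}
\eps(\xi,K;f)\les K^{-1/\bar p}\|f\|_{\FL^{0,\bar p}},
\end{equation}
so \eqref{H} holds. We also have
\begin{equation}\label{cube}
\big\|\jb j^{s/3}\eps(j,1;f)\big\|_{\ell^{3p}_j}\les\|f\|_{\FL^{s,p}} .
\end{equation}
Indeed, $\eps(j,1;f)^2\sim\sum_l\jb{j-l}^{-2\s}|\ft f(l)|^2$. The terms with
$|l|\ge|j|/2$ are handled by Young's inequality. The other terms contribute at
most $\jb j^{-2\s+\max(0,1-2/p-2s)+}\|f\|_{\FL^{s,p}}^2$, which suffices by the
choice of $\s$. By \eqref{cube} and precompactness, $(j,1)$ is good for
$|j|\ge j_0$, with $j_0$ uniform.

For such $j$, write $\eps=\eps(j,1)$ and consider the conserved quantity
\[
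I_j=\frac1{\pi i}\oint_{|2\kk-ij|=\frac12}(k-\kk)\,d\kk .
\]
Its quadratic part is $\mu|\ft u(j)|^2$, and the terms of degree at least six
are $O(\eps^6)$. The quartic term of $k$ is
\[
-\fint q\,\big[(2\kk-\dd_x)^{-1}q\big]\big[(2\kk+\dd_x)^{-1}r\big]^2 .
\]
It is analytic inside the circle when $\ft u(j)=0$. By multilinearity, it
therefore contributes $O(|\ft u(j)|\eps^3)$ to $I_j$. Comparing the times $0$
and $t$, we get
\[
|\ft u(t,j)|\les|\ft u_0(j)|+\eps(j,1)^3,\qquad|j|\ge j_0 .
\]
By \eqref{cube}, the right-hand side has uniformly small tails in $X$. The
remaining modes are controlled by the $H^{-\s}$-norm.
\end{proof}

For $(\xi,K)$ good and $\kk\in\Omega(\xi,K)$, we define the \emph{phase}
\[
F(t,\kk)=\Phi(t,\kk)+4tk^3,\qquad
\Phi(t,\kk)=\frac1{2\pi}\int_0^{2\pi}\big(\varphi(t,x)-\varphi(0,x)\big)\,dx .
\]
The symmetry $\kk\to-\bar\kk$ and the bound
$\|\al\be\|_{L^1}\les\eps(\xi,K)^2/K$ give
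\begin{equation}\label{sym}
k(-\bar\kk)=-\cj{k(\kk)},\qquad
F(t,-\bar\kk)=-\cj{F(t,\kk)}+O\big(\eps(\xi,K)^2/K\big).
\end{equation}
Write $d=k-\kk$. Integrating by parts and using \eqref{ric}, we find
\begin{gather*}
\fint q_x\al=-\mu M+2\kk d+\fint q^2\al^2,\\
\fint q_{xx}\al=-i\mu P+2\kk\fint q_x\al
+\fint\big(2\kk q^2\al^2-q^2r\al+q^3\al^3\big).
\end{gather*}
We insert these in $\dd_t\Phi=\fint(A+B\al)$, where
$\fint A=-4\kk^3-4\mu M\kk-i\mu P$, and obtain
\begin{equation}\label{Ft}
\dd_tF=3\Big(\fint q^2r\al-2\mu Md\Big)-6\kk\Big(\fint q^2\al^2-2d^2\Big)
-\Big(\fint q^3\al^3-4d^3\Big).
\end{equation}
For a fixed smooth solution, $(\xi,1)$ is good for large $|\xi|$, and the fixed
point equation gives $\|\al\|_{L^\infty}=O(|\kk|^{-1})$ as $\kk\to\infty$ with
$|\Re\kk|\ge1$. Hence, with a constant depending on $u$ and $t$,
\begin{equation}\label{decay}
F(t,\kk)=O(|\kk|^{-1})\qquad\text{as }\kk\to\infty,\ |\Re\kk|\ge1 .
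\end{equation}

\section{Phase estimate}\label{sec:phase}
For large $R$, let $\cS=\{|\kk|\ge R,\ |\Re\kk|\ge|\kk|/4\}$ and
$\cS_+=\cS\cap\{\Re\kk>0\}$.

\begin{proposition}\label{pr:F}
Let $u$ be a smooth solution whose data satisfy \eqref{H}. There are
$R,\eta>0$, depending only on the constants in the hypotheses, such that
\begin{equation}\label{Fprime}
|\dd_\kk F(t,\kk)|\les(1+|t|)\sum_{L\ge|\kk|}\frac{e_L}L,\qquad\kk\in\cS_+,
\end{equation}
where we may take
\begin{enumerate}
\item[(a)] $e_L=L^{-\eta}+m(L)^3/L$;
\item[(b)] $e_L=L^{-\eta}$, if $\|u_0\|_{\FL^{0,p}}\le C_0$ for some
$2\le p<\frac2{1-2\s}$;
\item[(c)] $e_L=L^{-\eta}+m(L)^2/L$, if $\mu=1$ and $\vartheta=\frac12$.
\end{enumerate}
\end{proposition}

Integrating along rays and using \eqref{decay} and \eqref{sym}, we deduce
\begin{equation}\label{Fbd}
|F(t,\kk)|\les(1+|t|)\sum_{L\ge|\kk|}e_L,\qquad\kk\in\cS .
\end{equation}

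Here we prove (a) and (b). The idea is to compare the values of $F$ on the two
sides of the imaginary axis. A subscript $i\in\{1,2\}$ denotes evaluation at
$\kk_i$, and
\[
h=\kk_1-\kk_2,\qquad\vs=\kk_1+\kk_2,\qquad H=k_1-k_2,\qquad\Delta F=F_1-F_2 .
\]
Define
\begin{gather*}
\tau=\frac{1+\al_1\be_2}{1-\al_1\be_2},\qquad
a=\frac{q\al_1-r\be_2}{1-\al_1\be_2},\qquad
b=\frac{q\al_1+r\be_2}{1-\al_1\be_2},\\
\mathcal L=h^3\fint\big(\vs(3\tau^2-1)+2\tau a\big),\qquad
E=\int_0^t\mathcal L\,dt'-2tH^3(k_1+k_2).
\end{gather*}

\begin{lemma}\label{lm:two}
Let $(\xi,K)$ be good and $\eps=\eps(\xi,K)$. At $\kk_1=K+i\xi/2$,
$\kk_2=-K+i\xi/2$, and for $i=1,2$, we have
\begin{gather}
\Delta F\,\dd_{\kk_i}k_i-H\,\dd_{\kk_i}F_i=\dd_{\kk_i}E+O(\eps^2/K),
\label{two}\\
|E|+K|\dd_{\kk_i}E|\les|t|(|\xi|+K)K^2\eps^2 .\label{E}
\end{gather}
\end{lemma}

\begin{proof}
Let $\kk_1,\kk_2$ vary in discs of radius $K/10$. By Cauchy's estimates, each
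$\kk_i$-derivative then costs a factor $K^{-1}$. Lemma \ref{lm:ric} and
\eqref{prod} give $\|\tau-1\|_{L^1}\les\eps^2/K$ and
$|\fint\tau a|\les\eps^2$. Since $k_i=\kk_i+O(\eps^2)$, \eqref{E} follows.

\smallskip\noindent\textbf{Step 1: a conservation law.}
Let $W=\det(\psi^+(\kk_1),\psi^-(\kk_2))$, $\rho=W_x/W$ and $J=W_t/W$. Let
$\Pi$ be the projection onto $\psi^+(\kk_1)$ along $\psi^-(\kk_2)$. Then
$\tau,a,b$ are the traces of $\Lambda\Pi$, $\mathbf Q\Pi$,
$\Lambda\mathbf Q\Pi$, and
\[
\rho=h\tau,\qquad J=\tr\big((\mathbf V_1-\mathbf V_2)\Pi\big),\qquad
\Pi_x=\mathbf U_1\Pi-\Pi\mathbf U_2-\rho\Pi .
\]
The last equation gives
\begin{equation}\label{taux}
\tau_x=2b+h(1-\tau^2),\qquad
b_x=\tr(\Lambda\mathbf Q_x\Pi)-\vs a+2qr\tau-h\tau b .
\end{equation}
We also have
\[
h^{-1}(\mathbf V_1-\mathbf V_2)=(2qr-6\mu M-3\vs^2-h^2)\Lambda
-4\vs\mathbf Q-2\Lambda\mathbf Q_x .
\]
Eliminating $\mathbf Q_x$ and $b$ by \eqref{taux}, we get
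\begin{equation}\label{J}
J=(6qr-6\mu M-3\vs^2)\rho-6\vs ha-\rho_{xx}-3\rho\rho_x-\rho^3 .
\end{equation}

\smallskip\noindent\textbf{Step 2: an exact derivative.}
Let a prime denote $\dd_{\kk_1}$. We claim that
\begin{equation}\label{exact}
\fint(\rho'J-\rho J')=\mathcal L' .
\end{equation}
The vector $(\tau',a',b')$ is a multiple of $(2\be_2,q-r\be_2^2,q+r\be_2^2)$,
whence
\begin{equation}\label{rel}
\tau a'-a\tau'=b',\qquad\tau b'-b\tau'=a' .
\end{equation}
Write $\equiv$ for equality up to the $x$-derivative of a periodic function.
By \eqref{J} and \eqref{rel},
\begin{equation}\label{five}
\rho'J-\rho J'\equiv\big[6\vs\rho^2+6\vs h^2b'\big]
+\big[6h\rho a-6\rho\rho_x\rho'+2\rho^3\rho'\big].
\end{equation}
By \eqref{taux}, $2b'=\tau'_x+\tau^2-1+2h\tau\tau'$, so the first bracket is
$\equiv\vs(h^3(3\tau^2-1))'$. Next, \eqref{rel} gives
$(\tau a)'=(2\tau^2-1)b'-2\tau b\tau'$, and therefore
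\[
2(\tau a)'\equiv(2\tau^2-1)(\tau^2-1)+2h\tau^3\tau'-6\tau\tau_x\tau' .
\]
Thus the second bracket in \eqref{five} is
$\equiv(2h^3\tau a)'+h^3(3\tau^2-1)$. This proves \eqref{exact}.

For the $\kk_2$-derivative, the right-hand sides in \eqref{rel} change sign.
Reversing the signs of $h,\tau,a,b$ restores \eqref{rel}, preserves $\rho$,
\eqref{J} and the first equation in \eqref{taux}, and reverses the sign of
$\mathcal L$. Hence \eqref{exact} holds for $\dd_{\kk_2}$ with $-\mathcal L$ in
place of $\mathcal L$.

\smallskip\noindent\textbf{Step 3: integration in time.}
Write $\log W=Hx+w_0(t)+w(t,x)$, with $w$ periodic and of mean zero. For either
derivative,
\[
\fint(\rho'J-\rho J')=\frac d{dt}\Big(H'w_0-Hw_0'+\fint w\,w_x'\Big).
\]
Since $w_x=h(\tau-\fint\tau)$, we have $\|w\|_{L^\infty}\les\eps^2$ and
$\|w_x'\|_{L^1}\les\eps^2/K$. Moreover,
$W=e^{\varphi_1-\varphi_2}(1-\al_1\be_2)/(1-\al_2\be_2)$, so
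$w_0(t)-w_0(0)=\Phi_1-\Phi_2+O(\eps^2/K)$. Integrating \eqref{exact} in time
gives \eqref{two} with $\Phi$ and $\int_0^t\mathcal L$ in place of $F$ and $E$.
Finally, the pair $-4tk^3$ and $2tH^3(k_1+k_2)$ satisfies the same identity
with no error, and we subtract it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:F} \textup{(a)} and \textup{(b)}]
Let $K(\xi)$ be the least $K\ge1$ such that $(\xi,K)$ is good. By \eqref{eps}
and \eqref{H}, this function is $1$-Lipschitz, and for large $L$,
\begin{equation}\label{Kbd}
K(\xi)\les1+m(L)\ll L\qquad\text{if }|\xi|\le L .
\end{equation}
Consider the curves $\kk_1=K(\xi)+i\xi/2$ and $\kk_2=-K(\xi)+i\xi/2$. The
functions $k$ and $F$ are analytic to the right of the first curve and to the
left of the second. Fix $\kk_0\in\cS_+$, and put $k_0=k(\kk_0)$,
$g(k)=(k-k_0)^{-1}$ and $\varrho=|\xi|+|\kk_0|$. For large $R$, the segment
$[k_2,k_1]$ has distance $\sim\varrho$ from $k_0$. Since $|k-\kk|\le10^{-3}$,
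the only pole of $g$ is the simple pole at $\kk_0$. By \eqref{decay} and the
residue theorem,
\[
|\dd_\kk F(\kk_0)|\les\Big|\int_{\xi\in\R}F_1\,dg_1-F_2\,dg_2\Big| .
\]

For $f\in\{F,g\}$, write
\[
f^\circ=\tfrac12(f_1+f_2),\qquad D_f=\Delta f/H,\qquad
\omega_f=\Delta f\,dk^\circ-H\,df^\circ ,
\]
where $k^\circ=\frac12(k_1+k_2)$. Multiply \eqref{two} by $d\kk_i$, and take
the sum and the difference of the two identities. This gives
\[
2\omega_F=dE+O(\eps^2/K)\,d\xi,\qquad
K^2|dD_F|\les\big(|t|\varrho K\eps^2+\eps^2/K\big)\,d\xi,
\]
with $K=K(\xi)$ and $\eps=\eps(\xi,K(\xi))$. Also $2\omega_g=dE_g$, where
\[
E_g=2\int_{k_2}^{k_1}g\,dk-H(g_1+g_2)=O(K^3\varrho^{-3}),\qquad
D_g=O(\varrho^{-2}),\qquad dD_g=O(\varrho^{-3})\,d\xi .
\]
We now use the algebraic identity
\[
F_1\,dg_1-F_2\,dg_2=D_g\,\omega_F-D_F\,\omega_g+d(F^\circ\Delta g)
\]
and integrate by parts in the first two terms. There are no boundary terms, by
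\eqref{decay}, \eqref{E} and the fact that $K(\xi)=1$ for large $|\xi|$. We
obtain
\begin{align*}
|\dd_\kk F(\kk_0)|
&\les\int|E||dD_g|+|E_g||dD_F|+|D_g|\frac{\eps^2}K\,d\xi\\
&\les(1+|t|)\int\frac{K^2\eps^2}{\varrho^2}\,d\xi
\les(1+|t|)\sum_{L\ge|\kk_0|}\frac1{L^2}\int_{|\xi|\le L}K^2\eps^2\,d\xi .
\end{align*}

It remains to bound the last integral by $Le_L$. Direct integration gives
\begin{equation}\label{L2}
\int_{|\xi|\le L}\eps(\xi,1)^2\,d\xi\les L^{1-2\s}m(L)\les L^{1-\eta}.
\end{equation}
In case (b), $K(\xi)$ is bounded by \eqref{epsFL}, and we are done. In general,
\eqref{L2} handles the set where $K(\xi)=1$. As $4\s>1$, Minkowski's inequality
gives
\[
\int_{|\xi|\le L}\eps(\xi,K')^4\,d\xi\les m(L)^2/K',\qquad1\le K'\le L .
\]
Hence $\{|\xi|\le L:K(\xi)>K'\}$ has measure $O(m(L)^2/K')$. We sum over dyadic
$K'$, using \eqref{Kbd}, and find that the set where $K(\xi)>1$ contributes
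$O(1+m(L)^3)$. This proves (a).
\end{proof}

\section{Improved phase estimate in the defocusing case}\label{sec:def}
We now prove Proposition \ref{pr:F} (c), so $\mu=1$ and $m(L)\les L^{1/2}$.
Finite gap potentials are smooth and dense in $H^4(\T)$ \cite{GK1,GK2}. By
\eqref{Ft} and continuity of the flow in $H^4(\T)$, we may assume that $u_0$ is
such a potential. The spectrum $\cB\subset i\R$ of the first equation in
\eqref{lax} is then the imaginary axis with finitely many bounded open
intervals (the gaps) removed. We use the following classical facts; see
\cite{GK2}, \cite[Chapter 3]{GH} and \cite{MO,KK}.
\begin{enumerate}
\item[(F1)] The functions $\al,\be,k$ extend analytically to $\Re\kk>0$, with
$|\al|,|\be|<1$. Also $\al,\be$ and $k-\kk$ extend analytically to a
neighborhood of $\kk=\infty$, where they vanish.
\item[(F2)] The map $k=v+i\zeta$ is conformal from $\{\Re\kk>0\}$ onto
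$\cK=\{v>0\}\setminus\bigcup_j\big([0,h_j]+ij/2\big)$. It sends $\cB$ to the
imaginary axis and the $j$th gap to the two sides of the $j$th slit. The even
extension of $v$ in $\Re\kk$ is continuous, harmonic off $\cB$, zero on $\cB$,
and satisfies $v\ge|\Re\kk|$.
\item[(F3)] Let $e^\pm(t,\kk)$ be the sum of the two components of $\psi^\pm$
at $(t,0)$, divided by its value at $(0,0)$. These are the two branches of a
Baker-Akhiezer function. They are real and meromorphic on the gaps, and
$e^-=\cj{e^+}$ on $\cB$. Their divisor consists of one simple zero
$\gamma_j(t)$ and one simple pole $\gamma_j(0)$ over the closure of each gap
(the Dirichlet eigenvalues).
\end{enumerate}

\begin{lemma}\label{lm:comb}
Regard $z=v-\Re\kk$ as a function of $k$, with $z=v$ on the slits. For large
$L$,
\begin{equation}\label{z}
\max_{|j|\le L}h_j^2+\sup_{|k|\le L}z^2+\int_{|k|\le L}|\nabla z|^2\les m(L),
\qquad\sum_{|j|\le L}h_j\les L^{3/4}.
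\end{equation}
The gaps that meet $\{|\kk|\le L\}$ have index $|j|\les L$.
\end{lemma}

\begin{proof}
The function $z\ge0$ is superharmonic in $\{v>0\}$ and vanishes on the axis and
at infinity. It is thus the Green potential of a measure $\nu$ on the slits.
The Green's function of the half-plane lies between $2vv'/|k+\bar k'|^2$ and
$2vv'/|k-k'|^2$. At $k(L)=L+O(1)$ we have $z\les m(L)/L$, by \eqref{k}. Hence
\begin{equation}\label{nu}
\int v'(1+|k'|/L)^{-2}\,d\nu(k')\les m(L).
\end{equation}
Comparison with a single slit gives, for $\wt k=k-ij/2$,
\[
z\ge\Re\Big(\wt k-\big(\wt k^2-h_j^2\big)^{1/2}\Big)
\ges\frac{h_j^2\,v}{(|\wt k|+h_j)^2}.
\]
Evaluating at $k(L)$ bounds $h_j$.

Let $|k|\le L$. If $v\le Cm(L)^{1/2}$, we use $z\le v$. Otherwise
$|k-k'|\ges v$ on the slits with $|\zeta'|\le4L$ and $|k-k'|\ges|k'|$ on the
others, so \eqref{nu} gives $z\les m(L)/v\les m(L)^{1/2}$. For a cutoff $\chi$
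at scale $L$,
\[
\int\chi^2|\nabla z|^2=2\pi\int\chi^2v\,d\nu+\frac12\int z^2\Delta(\chi^2)
\les m(L).
\]

On the semicircle of radius $\rho<\min(h_j,\frac14)$ about $ij/2$, the function
$z$ takes the values $0$ and $\rho$. The bound on the Dirichlet integral
therefore gives $\sum_{|j|\le L}\min(h_j,1)^2\les m(L)$. Consequently
$\sum_{|j|\le L}h_j\les(Lm(L))^{1/2}+m(L)^{3/2}\les L^{3/4}$.

Finally, as in \eqref{L2}, there are $\xi_\pm\in\pm[4L,8L]\cap(\Z+\frac12)$
with $(\xi_\pm,1)$ good. Then $|k-\kk|\le1$ on the rays $\Im\kk=\xi_\pm/2$,
$\Re\kk\ge0$. The last claim follows because $\zeta$ is monotone along $i\R$.
\end{proof}

\begin{lemma}\label{lm:green}
Let $G$ be the Green's function of $\C\setminus\cB$. If $\Re\kk\ge|\kk|/10$ and
$|\kk|$ is large, then
$\sum_j\sup\{G(\kk,\gamma):\gamma\text{ in the $j$th gap}\}\les|\kk|^{-1/4}$.
\end{lemma}

\begin{proof}
For $y\in\R$, the function $v(\kk)-|\Re\kk-y|+|y|$ is nonnegative and
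superharmonic on $\C\setminus\cB$. Its Riesz measure is a fixed multiple of
length on the line $\Re\kk=y$, and it is at most $2v(\kk)$. Hence
$\int_\R G(\kk,y+ix)\,dx\les|\kk|$, uniformly in $y$.

Let $\gamma=ix_0$ lie in the $j$th gap, and let $\rho=c(|\kk|+|\gamma|)$ with
$c$ small. Away from its pole, $G(\kk,\cdot)$ is subharmonic. The mean value
inequality thus gives $G(\kk,y+ix)\les|\kk|/\rho$ on the square
$|y|,|x-x_0|\le\rho$. The function $2v/\rho+((x-x_0)^2-y^2)/\rho^2$ is harmonic
off $\cB$, nonnegative on $\cB$, and at least $1$ on the boundary of the
square. By the maximum principle, $G(\kk,\gamma)\les h_j|\kk|/\rho^2$. By Lemma
\ref{lm:comb}, the sum is $\les\sum_{L\ge|\kk|}|\kk|L^{-2}L^{3/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:F} \textup{(c)}]
\textbf{Step 1: the part of $F$ that is linear in time.}
By (F3), $\frac12\log|e^+/e^-|$ extends evenly across the gaps, and
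\[
\frac12\log\Big|\frac{e^+}{e^-}\Big|=t\,\cU
+\frac12\sum_j\big(\pm G(\kk,\gamma_j(t))\pm G(\kk,\gamma_j(0))\big),
\]
where $\cU$ is even, harmonic off $\cB$ and zero on $\cB$. By (F1) and
\eqref{Ft}, $U:=\cU+4\Re k^3$ tends to zero as $\kk\to\infty$ in $\Re\kk\ge0$.
By the maximum principle these properties determine $\cU$, so it does not
depend on $t$. Let $F_\infty$ be the analytic function on $\Re\kk>0$ with real
part $U$ and $F_\infty(\infty)=0$. Since $\cU$ is even, $\Im(F_\infty-4k^3)$ is
constant on each gap. In the $k$-plane, therefore,
\begin{equation}\label{bc}
U=0\ \text{ on }\{v=0\},\qquad
\Im F_\infty=\text{const}+12\zeta v^2\ \text{ on each slit}.
\end{equation}

By Lemma \ref{lm:ric}, $\frac12\log|e^+/e^-|=\Re\Phi+O(\eps\log(2K))$ on
$\Omega(\xi,K)\cap\{\Re\kk>0\}$ for good $(\xi,K)$. Thus $\Re(F-tF_\infty)$ is
bounded in $t$, locally uniformly on these sets. By Lemma \ref{lm:green} it is
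$O(|\kk|^{-\eta})$ for $\Re\kk\ge|\kk|/10$ and $|\kk|$ large, so
$\dd_\kk(F-tF_\infty)=O(|\kk|^{-1-\eta})$ on $\cS_+$. It remains to prove that
\begin{equation}\label{goal}
|\dd_kF_\infty(k_0)|\les\sum_{L\ges|k_0|}m(L)^2/L^2,\qquad k_0\in k(\cS_+).
\end{equation}

\smallskip\noindent\textbf{Step 2: a local energy estimate.}
For large $L$, let $U_L=U-vU(L)/L$. We claim that
\begin{equation}\label{energy}
\|\lambda\nabla U_L\|_{L^2(\cK)}\les L\,m(L),\qquad\lambda=(1+|k|/L)^{-3}.
\end{equation}
Fix a small $c>0$. In the cone $\mathcal C=\{v\ge c(L+|\zeta|)\}$, Lemma
\ref{lm:two} applies with $\kk_1=k+O(1)$ and $K\eps^2\les_cm(|k|)$. By
\eqref{sym}, $H=2v$ and $\Delta F=2\Re F_1+O(1)$. Divide \eqref{two} by $t$ and
let $t\to\infty$. We get $|\dd_kF_\infty-U/v|\les_cm(|k|)$, which means that
$|\nabla(U/v)|\les_cm(|k|)/|k|$. Integrating from the point $L$ and using
\eqref{eps}, we obtain
\begin{equation}\label{cone}
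|U_L|\les_cm(L)|k|^2/L\qquad\text{in }\mathcal C .
\end{equation}

Let $V_L$ be a harmonic conjugate of $U_L$, and let $Z=12\zeta z^2$. By
\eqref{bc}, $U_L=0$ on the axis and $dV_L=dZ$ along the slits. Two applications
of Stokes' theorem give
\[
\int_\cK\nabla(\lambda^2U_L)\cdot\nabla U_L
=\int_{\dd\cK}\lambda^2U_L\,dV_L=\int_{\dd\cK}\lambda^2U_L\,dZ
=\int_\cK d(\lambda^2U_L)\wedge dZ .
\]
There is no contribution from infinity, since $F_\infty$ and $k-\kk$ are
analytic there. Hence
\[
\|\lambda\nabla U_L\|_{L^2}\les\|\lambda\nabla Z\|_{L^2}
+\|U_L\nabla\lambda\|_{L^2}.
\]
By \eqref{z} and \eqref{eps}, the first term on the right is $O(Lm(L))$. By
\eqref{cone}, the part of the second term coming from $\mathcal C$ is
$O_c(Lm(L))$. Outside $\mathcal C$, we apply Poincar\'e's inequality on the
segments $0<v<c(L+|\zeta|)$, using $U_L=0$ at $v=0$. This part is then at most
$Cc\|\lambda\nabla U_L\|_{L^2}$, with $C$ independent of $c$, and it can be
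absorbed. This proves \eqref{energy}.

\smallskip\noindent\textbf{Step 3: Cauchy's formula.}
Reflect $F_\infty$ across the axis. By \eqref{bc}, its jump across the doubled
slit $[-h_j,h_j]+ij/2$ is the jump $[U](v)$ of $U$. This jump is odd in $v$ and
vanishes at $v=0$ and $v=\pm h_j$. With $\varpi=i\zeta-k_0$, integration by
parts gives
\[
\int_{-h_j}^{h_j}\frac{[U]\,dv}{(v+\varpi)^2}
=\int_0^{h_j}\Big(\frac1{\varpi+v}+\frac1{\varpi-v}-\frac2\varpi\Big)d[U]
=2\int_0^{h_j}\omega\,d[U],\qquad\omega=\frac{z^2}{\varpi(\varpi^2-z^2)} .
\]
Choose cutoffs $\chi_L$, for dyadic $L\ges|k_0|$, whose sum is $1$ on the
slits. We require that $|k|\les L$ and $|\varpi|\sim L$ on the support of
$\chi_L$, and that $|\nabla\chi_L|\les L^{-1}$. Since $\chi_L\omega$ takes the
same values on both sides of each slit, $\int_{\dd\cK}\chi_L\omega\,dv=0$.
Therefore
\[
|\dd_kF_\infty(k_0)|\les\sum_L\Big|\int_{\dd\cK}\chi_L\omega\,dU_L\Big|
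=\sum_L\Big|\int_\cK d(\chi_L\omega)\wedge dU_L\Big| .
\]
By \eqref{z}, $\|\nabla(\chi_L\omega)\|_{L^2}\les L^{-3}m(L)$. Together with
\eqref{energy}, this proves \eqref{goal}.
\end{proof}

\section{Global well-posedness}\label{sec:gwp}
The next lemma shows that the behavior of the phase at infinity determines the
limit of a sequence of solutions.

\begin{lemma}\label{lm:liou}
Let $u_n,\wt u_n$ be smooth solutions whose data satisfy \eqref{H} uniformly
and converge to the same limit in $H^{-\s}$. Suppose that $t_n,\wt t_n\to t_*$,
and that $u_n(t_n)\to w$ and $\wt u_n(\wt t_n)\to\wt w$ in $H^{-\s}$. Suppose
also that the phases $F_n(t_n,\cdot)$ and $\wt F_n(\wt t_n,\cdot)$ are
uniformly bounded on $\cS$, and that for some $\theta\in i\R$,
\[
\lim_{\kk\to+\infty}\limsup_{n\to\infty}
\big|F_n(t_n,\kk)-\wt F_n(\wt t_n,\kk)-\theta\big|=0 .
\]
Then $w=e^{2\theta}\wt w$.
\end{lemma}

\begin{proof}
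Fix $x\in[0,2\pi]$. Let $\Psi_n(\kk)$ be the value at $(t_n,x)$ of the matrix
solution of \eqref{lax} for $u_n$ that equals $I$ at $(0,0)$. It is entire in
$\kk$, of order at most three, and has determinant one. On $\cS$,
\begin{equation}\label{Psi}
\Psi_n=Y[u_n(t_n)](x)\;e^{(k_nx-4t_nk_n^3+F_n)\Lambda}\;Y[u_n(0)](0)^{-1},
\end{equation}
where
\[
Y=\begin{pmatrix}1&\be\\\al&1\end{pmatrix}
\diag\Big(e^{\wt\varphi},\frac{e^{-\wt\varphi}}{1-\al\be}\Big).
\]
By Lemma \ref{lm:ric}, $Y=I+O(|\kk|^{-\eta})$, and $Y$ and $k$ depend
continuously on the potential in $H^{-\s}$.

In particular, $|\Psi_n|\les e^{C|\kk|^3}$ on $\cS$, uniformly in $n$. The
complement of $\cS$ is the union of a disc and two sectors of opening
$2\arcsin\frac14<\frac\pi4$, on which $\Re\kk^4\ges|\kk|^4$. The maximum
principle for $e^{-\kk^4}\Psi_n$ gives $|\Psi_n|\les e^{|\kk|^4}$ there, again
uniformly in $n$. The same holds for $\wt\Psi_n$. Along a subsequence, $\Psi_n$
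and $\wt\Psi_n$ converge to entire functions $\Psi$ and $\wt\Psi$, and the
phases converge in the interior of $\cS$ to bounded functions $f$ and $\wt f$.
The initial data have the same limit, so \eqref{Psi} gives
\[
\Psi\wt\Psi^{-1}=Y[w](x)\,e^{(f-\wt f)\Lambda}\,Y[\wt w](x)^{-1}
\qquad\text{in the interior of }\cS .
\]

The entire function $\Psi\wt\Psi^{-1}$ is thus bounded on $\cS$ and has order
at most four. By the Phragm\'en-Lindel\"of principle it is bounded on $\C$,
hence constant. Letting $\kk\to+\infty$, we see that it equals
$e^{\theta\Lambda}$. Comparing first columns gives
$\al[w]=e^{-2\theta}\al[\wt w]$ for all $x$ and all large $\kk>0$. Finally, by
\eqref{ric} and Lemma \ref{lm:ric}, $2\kk\al\to r$ in $\mathcal D'(\T)$ as
$\kk\to+\infty$. Hence $w=e^{2\theta}\wt w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gwp}]
Necessity follows from Theorem \ref{th:ill}, proved below. Global
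well-posedness in $\FL^{s,p}(\T)$ for $s\ge\frac12$ and $1\le p<\infty$ is
proved in \cite{Ch2}. So let $X=\FL^{s,p}$ with $0\le s<\frac12$, or $X=H^s$
with $s_*\le s<0$, and choose $\s$ as in Lemma \ref{lm:cpt}. Let $u_n$ be
smooth solutions whose data converge in $X$.

We apply Proposition \ref{pr:F} (b) if $s\ge0$, (a) if $s<0$ and $\mu=-1$, and
(c) if $s<0$ and $\mu=1$. In each case $\sum_{L\ge R'}e_L\to0$ as
$R'\to\infty$, uniformly in $n$. In the last two cases this follows from
\eqref{tail} and
\[
\sum_{L\ge R'}\frac{m(L)^3}L\le\Big(\sum_{L\ge R'}L^{-\frac13}m(L)\Big)^3,
\qquad
\sum_{L\ge R'}\frac{m(L)^2}L\le\Big(\sum_{L\ge R'}L^{-\frac12}m(L)\Big)^2 .
\]
By \eqref{Fbd}, the phases are bounded on $\cS$ and tend to zero at infinity,
uniformly in $n$ and $|t|\le T$.

By Lemma \ref{lm:cpt}, the set of all $u_n(t)$ is precompact in $X$. Lemma
\ref{lm:liou} with $\theta=0$ shows that all limit points of $u_n(t_n)$, for
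all sequences $t_n\to t_*$, coincide. Call this limit $u(t_*)$. Then
$u_n(t_n)\to u(t_*)$ whenever $t_n\to t_*$, so $u$ is continuous and $u_n\to u$
in $C([-T,T];X)$. Interlacing two sequences shows that $u$ depends only on the
limit of the data. A diagonal argument shows that it depends on it
continuously.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For real-valued data, mKdV1 and mKdV2 coincide. In general, with the
normalization of Section 1, the solution of mKdV1 with data
$\mathbf P_{\le N}u_0$ is $e^{i\mu P_Nt}v_N$. Here
$P_N=P(\mathbf P_{\le N}u_0)$ and $v_N$ solves \eqref{mkdv2}. By Theorem
\ref{th:gwp}, $v_N$ converges, and its limit is nonzero for small $|t|$. So
convergence of $P_N$ implies convergence of the solutions. Conversely,
convergence of the solutions forces $e^{i\mu P_Nt}$ to converge uniformly near
$t=0$, and then $P_N$ is a Cauchy sequence.
\end{proof}

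\section{Ill-posedness in $H^s(\T)$ for $s<s_*$}\label{sec:ill}
\begin{proof}[Proof of Theorem \ref{th:ill} \textup{(ii)}]
Take $\s=\frac38$, and let $u=u_N$ be the solution with data
\[
1+N^{1/4}e^{iNx}\quad\text{if }\mu=1,\qquad\qquad
1+A_0\sum_{|j|\le N^{1/3}}e^{i(N+j)x}\quad\text{if }\mu=-1,
\]
where $A_0$ is a large constant. Then $M\sim N^{-2s_*}$, and the data tend to
$1$ in $H^s$ for every $s<s_*$. In this proof, $\|\cdot\|_p$ is the
$L^p(\T)$-norm.

\smallskip\noindent\textbf{Step 1: the size of the solution.}
We use the classical conserved quantities (see \cite{LPSV}, for example)
\begin{gather*}
H_3=\fint|u_x|^2+\mu|u|^4,\qquad
H_4=\fint\Im(\bar u_xu_{xx})+3\mu|u|^2\Im(\bar uu_x),\\
H_5=\fint|u_{xx}|^2+6\mu|u|^2|u_x|^2+\mu\big((|u|^2)_x\big)^2+2|u|^6 .
\end{gather*}
Put $f=(\dd_x-iN)u$ and $\Xi=N^{-1}\|f_x\|_2$. Then
\[
\mathcal H:=H_5-2NH_4+N^2H_3=N^2\big(\Xi^2+\mu\|u\|_4^4\big)
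+O\Big(\fint N|u|^3|f|+|u|^2|f|^2+|u|^6\Big).
\]
Write $u=w+e^{iNx}v$, where $w$ contains the frequencies $j<N/2$, so that
$\|w_x\|_2+\|v_x\|_2\les\Xi$.

Suppose that $\Xi\le N^{0.51}$, as is true at $t=0$. Conservation of
$NM-P=\sum_j(N-j)|\ft u(j)|^2=N$ gives $N\|w\|_2^2\les N+M^{1/2}\Xi\les N$.
By the Gagliardo-Nirenberg inequality,
\[
\|w\|_2\les1,\qquad\|w\|_4^4\les1+\Xi,\qquad
\|u\|_\infty^2\les M^{1/2}\Xi+M\les N^{0.76}.
\]
Since $f=e^{iNx}v_x+w_x-iNw$, H\"older's inequality now gives
\begin{equation}\label{Hcal}
N^{-2}\mathcal H=\Xi^2+\mu\|u\|_4^4+o\big(N+\|u\|_4^4\big).
\end{equation}
At $t=0$ we find $N^{-2}\mathcal H=N+o(N)$ if $\mu=1$, and
$-N^{-2}\mathcal H\sim N$ if $\mu=-1$ and $A_0$ is large. In the second case we
also have $\|u\|_4^4\le M\|u\|_\infty^2\les N^{1/2}\Xi+N^{2/3}$. In both cases
\eqref{Hcal} yields $\Xi^2+\|u\|_4^4\les N$. By continuity, this holds for all
$t$.

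If $\mu=1$, then \eqref{Hcal} and $\|u\|_4^4\ge M^2\ge N$ give
$\|u\|_4^4=N+o(N)$. If $\mu=-1$, then \eqref{Hcal} gives $\|u\|_4^4\ges N$,
while $M^2=o(N)$. Therefore, for all $t$,
\begin{equation}\label{wick}
-\mu\big(\|u\|_4^4-2M^2\big)\sim N .
\end{equation}
We also record that
\[
\|u\|_2+\|u\|_4\les N^{1/4},\qquad\|u\|_\infty\les N^{3/8},\qquad
\|w\|_4\les N^{1/8},\qquad\|v_x\|_2\les N^{1/2}.
\]

\smallskip\noindent\textbf{Step 2: the phase at $\kk_N=N^{9/10}$.}
The operator $(2\kk_N+\dd_x)^{-1}$ has norm $O(\kk_N^{-1})$ on $L^4$ and on
$L^\infty$. Thus $\|\al\|_\infty\les N^{3/8}/\kk_N$, and the terms $q\al^2$ and
$\bar w$ contribute $o(N^{-3/4})$ to $\|\al\|_4$. By Young's inequality,
\[
\Big\|(2\kk_N-iN+\dd_x)^{-1}\bar v-\frac{\bar v}{2\kk_N-iN}\Big\|_4
\les N^{-1}\kk_N^{-3/4}\|v_x\|_2=o(N^{-3/4}).
\]
It follows that $\|\al-i\mu\bar u/N\|_4=o(N^{-3/4})$, and so
\[
\fint q^2r\al=\frac iN\|u\|_4^4+o(1),\qquad d=\frac{i\mu M}N+o(N^{-1/2}).
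\]
The last two brackets in \eqref{Ft} contribute $o(1)$. Hence, for
$0\le t\le1$,
\begin{equation}\label{FN}
F_N(t,\kk_N)=\frac{3i}N\int_0^t\big(\|u\|_4^4-2M^2\big)\,dt'+o(1).
\end{equation}

\smallskip\noindent\textbf{Step 3: the phase at fixed $\kk$.}
We have $m(L)\les1+M\min(1,(L/N)^{3/4})\les L^{1/2}$. Proposition \ref{pr:F},
part (a) for $\mu=-1$ and part (c) for $\mu=1$, thus applies with
\[
e_L\les L^{-\eta}+\min\big((L/N)^{1/2},N/L\big).
\]
So the $F_N$ are uniformly bounded on $\cS$, and for $R\le\kk\le\kk_N$,
\[
|F_N(t,\kk)-F_N(t,\kk_N)|\les\sum_{L\ge\kk}e_L\min(1,\kk_N/L)
\les\kk^{-\eta}+(\kk_N/N)^{1/2}.
\]
Fix a small $t>0$. By \eqref{wick} and \eqref{FN}, along a subsequence
$F_N(t,\kk_N)\to\theta\in i\R$ with $0<|\theta|<\pi$, and $u_N(t)$ converges in
$H^{-\s}$. Lemma \ref{lm:liou} with $\wt u_N\equiv1$ shows that the limit is
$e^{2\theta}\ne1$.
\end{proof}

\appendix
\section{Norm inflation in $\FL^{s,p}(\T)$ for $s<0$ and $p\ne2$}
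\label{sec:app}
\begin{proof}[Proof of Theorem \ref{th:ill} \textup{(i)}]
The renormalizations do not change $|\ft u(t,j)|$, so we may work with
\eqref{mkdv}. Write
$u=\lambda e^{i(Nx+N^3t)}v(6N\lambda^2t,x+3N^2t)$. In the new time variable
$\tau$,
\begin{equation}\label{small}
v_\tau=i\mu|v|^2v+\frac\mu N|v|^2v_x-\frac i{2\lambda^2}v_{xx}
-\frac1{6N\lambda^2}v_{xxx}.
\end{equation}
The equation $v_\tau=i\mu|v|^2v$ has the solution
$e^{i\mu\tau\cos^2x}\cos x$. Its $L^2$-norm is constant, and its Fourier
coefficients tend to zero uniformly as $|\tau|\to\infty$, by van der Corput's
lemma. By interpolation, its $\FL^{0,p}$-norm tends to $0$ if $p>2$ and to
$\infty$ if $p<2$. After a translation in time we obtain, for each $n$, a
smooth solution $v^0$ and $\tau_0>0$ such that
\[
\|v^0(\tau_0)\|_{\FL^{0,p}}\ge n^2\|v^0(0)\|_{\FL^{0,p}} .
\]

Solve \eqref{small} with $v(0)=v^0(0)$ and
$\lambda=N^{-s}/(n\|v^0(0)\|_{\FL^{0,p}})$, and let $N\to\infty$. Since $s<0$,
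also $\lambda\to\infty$. The dispersive terms in \eqref{small} are
skew-adjoint, and the transport coefficient is real. The standard energy
estimate for $v-v^0$ therefore gives $v\to v^0$ in $C([0,\tau_0];H^l)$ for
every $l$. By dominated convergence, at $\tau=0$ and $\tau=\tau_0$,
\[
\|u\|_{\FL^{s,p}}=\lambda N^s\big(\|v^0(\tau)\|_{\FL^{0,p}}+o(1)\big).
\]
For large $N$, the norm of $u$ is thus at most $2/n$ at time $0$, and at least
$n/2$ at the time $\tau_0/(6N\lambda^2)\le1/n$.
\end{proof}

\end{document}
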